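\documentclass{llncs}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,cite}

\newtheorem{observation}{Observation}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Balanced $k$-Partition is Approximable within $O(\log^{2/3} n)$ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that, for every $k$ and every fixed $\eps>0$, a graph can be divided in quasi-polynomial time into $k$ parts of size at most $(1+\eps)\lceil n/k\rceil$, while cutting only $O(\log^{2/3}n)$ times as many edges as an optimal balanced $k$-partition. This breaks the $O(\log n)$ barrier for the problem. The same ratio holds for \textsc{Small Set Expansion}.
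\end{abstract}

\section{Introduction}\label{intro-sec}

Many algorithms begin by cutting a graph into pieces of prescribed size that have few edges between them. This is the dividing step of numerous divide-and-conquer methods. It is also the standard model for assigning communicating tasks to identical processors, where the number of pieces can be very large.

Let $G=(V,E)$ be a graph with $n$ vertices. A \emph{balanced $k$-partition} of $G$ divides $V$ into $k$ parts with at most $\lceil n/k\rceil$ vertices each, and its \emph{cost} is the number of edges that join different parts. The \textsc{Balanced $k$-Partition} problem asks for such a partition of least cost, where $k$ belongs to the input. The case $k=2$ is \textsc{Min-Bisection}. The version with a single part is \textsc{Small Set Expansion}: given $s$, find a non-empty set $S$ of at most $s$ vertices whose \emph{expansion} $|\partial S|/|S|$ is least. Here $\partial S$ is the set of edges with exactly one endpoint in $S$.

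\textsc{Min-Bisection} is NP-hard~\cite{GJS76}, and D\'iaz and Mertzios~\cite{DM17} showed that it stays NP-hard on unit disk graphs. Building on the preprint~\cite{OpenAI26}, Bonnet~\cite{Bonnet26} recently ruled out every constant approximation ratio for general graphs, unless $\mathrm{P}=\mathrm{NP}$. On the positive side, R\"acke~\cite{Racke08} obtained the ratio $O(\log n)$, and the ratio $O(\sqrt{\log n})$ is possible if the two sides need only be roughly equal~\cite{ARV09}. For general $k$ some imbalance must be allowed, since otherwise no finite ratio can be achieved unless $\mathrm{P}=\mathrm{NP}$~\cite{AR06}. For parts of size $2n/k$, Even, Naor, Rao, and Schieber~\cite{ENRS99} obtained the ratio $O(\log n)$, and Krauthgamer, Naor, and Schwartz~\cite{KNS09} the ratio $O(\sqrt{\log n\log k})$. For parts of size $(1+\eps)\lceil n/k\rceil$, the ratio $O(\log^{1.5}n)$ of Andreev and R\"acke~\cite{AR06} was improved to $O(\log n)$ by Feldmann and Foschini~\cite{FF15}.

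When both $k$ and $n/k$ are polynomial in $n$, none of these algorithms improves on the bound $O(\log n)$ of 1999. Moreover the semidefinite relaxation of~\cite{KNS09} is shown there to have integrality gap $\Omega(\log k)$. The situation is the same for \textsc{Small Set Expansion}, where the published ratios are $O(\log n)$~\cite{Racke08} and, for sets of size $(1+\eps)s$, $O(\sqrt{\log n\log(n/s)})$~\cite{Bansal14}. This is also an obstacle for \textsc{Min-Bisection}: by adding two large cliques to the graph, one can use a bisection algorithm to search for a set of any prescribed size. Random walks do find sets of volume $s^{1+\eps}$ with a guarantee independent of $n$~\cite{ABS15,KL12,OT12}. However, they turn conductance $\phi$ into $O(\sqrt{\phi/\eps})$, and so they give no bounded ratio.

\vspace{0.2cm}

\noindent\textbf{Our contribution.} We give randomized algorithms with running time $n^{O(\log^4 n)}$ and the following guarantees. For \textsc{Balanced $k$-Partition} let $s=\lceil n/k\rceil$.
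\begin{itemize}
\item For every fixed $\eps>0$, both \textsc{Balanced $k$-Partition} and \textsc{Small Set Expansion} are approximated within $O(\log^{2/3}(2s))$, by sets of size at most $(1+\eps)s$ (Theorems~\ref{sse-thm} and~\ref{main-thm}).
\item If sets of size $2s^{1+\eps}$ are allowed, then the ratio for both problems is $O(1/\eps)$ (Theorems~\ref{constant-thm} and~\ref{sse-thm}).
\end{itemize}
The results have two limitations. The running time is not polynomial, and we do not improve the ratio $O(\log n)$ for \textsc{Min-Bisection} with exactly equal sides.

The new ingredient is a way to round the Sherali--Adams relaxation~\cite{SA90}. This relaxation provides numbers $K(u,w)$ that behave like the probability that $u$ and $w$ share a part. Intersecting $r$ independent copies of a solution raises these numbers to the power $r$, and multiplies the cost only by $r$. If the copies were true partitions, every vertex $u$ could choose a uniformly random \emph{center} $w$ in its part of the intersection. Then $K(u,w)$ would typically be at least about $s^{-1/(r-1)}$, and so each center would be available to few vertices. The relaxation cannot express the uniform distribution on a part. We prove that a random walk with polylogarithmically many steps, on a suitable contraction of the part, is a good enough substitute.

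Several ideas are borrowed. Random walks were simulated inside the Sherali--Adams hierarchy by O'Donnell and Schramm~\cite{OS19}. Our analysis of the walk follows the martingale approach~\cite{LZ88} to the Varopoulos--Carne bound~\cite{Carne85,Var85}. Routing edges through cluster representatives is in the spirit of~\cite{Racke08}, and centers are turned into parts as in~\cite{KT02}. The two later stages, which shrink the parts and pack them, follow~\cite{CMM06,Bansal14} and~\cite{AR06}, respectively.

\vspace{0.2cm}

\noindent\textbf{Organization of the paper.} Section~\ref{prelim-sec} defines the relaxation and states the published results that we use. In Section~\ref{centers-sec} we construct the distributions from which the vertices choose their centers. In Section~\ref{partition-sec} we round these distributions and derive the algorithms. Section~\ref{conclusions} lists the questions that remain.

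\section{Preliminaries and Notation}\label{prelim-sec}

Graphs are simple and undirected, $n\geq2$, and $\log$ has base $2$. We write $[X]$ for the indicator of a statement $X$. Our problems are unweighted, but one proof needs edge weights $c_{uv}\in(0,1]$, so we allow them throughout; by default $c\equiv1$. The total weight of an edge set $F$ is $c(F)$, and the cost of a partition is the weight of the edges between its parts. An \emph{arc} $a=(u,v)$ is an oriented edge, and $c_a=c_{uv}$. It \emph{leaves} a set $C$ if $u\in C$ and $v\notin C$. When a partition is clear from the context, $u\sim v$ means that $u$ and $v$ lie in the same part. As is customary, we ignore the rounding errors of convex programming.

\begin{definition}\label{pseudo-def}
A \emph{pseudo-partition} $\mu$ of \emph{level} $\ell\geq3$ assigns to every set $A\subseteq V$ with $|A|\leq\ell$ a probability distribution $\mu_A$ on the partitions of $A$, so that restricting $\mu_A$ to any $B\subseteq A$ gives $\mu_B$. Its \emph{kernel} is the matrix $K(u,w)=\Pr_{\mu_{\{u,w\}}}(u\sim w)$, and its \emph{value} is
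\[
\val(\mu)=\sum_{uv\in E}c_{uv}\bigl(1-K(u,v)+n^{-3}\bigr).
\]
It is \emph{$s$-bounded} if $\sum_w K(u,w)\leq s$ for every $u\in V$.
\end{definition}

The term $n^{-3}$ is only a technical convenience. Since $\ell\geq3$, the function $1-K$ satisfies the triangle inequality. A true partition into parts of size at most $s$ defines an $s$-bounded pseudo-partition whose kernel is positive semidefinite. Among all $s$-bounded pseudo-partitions of level $\ell$ with such a kernel, one of least value can be computed in time $n^{O(\ell)}$ by semidefinite programming.

A real function of a partition $\PP$ of $V$ is \emph{$j$-local} if it depends only on the restriction of $\PP$ to some fixed set of at most $j$ vertices. It is \emph{$j$-positive} if it is a sum of non-negative $j$-local functions. The product of a $j$-positive and a $j'$-positive function is $(j+j')$-positive. The next lemma is standard, and we include its short proof.

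\begin{lemma}\label{functional-lem}
For every pseudo-partition $\mu$ of level $\ell$ there is a linear functional $\pE$ on the span of the $\ell$-local functions, such that $\pE f=\E_{\mu_A}f$ whenever $|A|\leq \ell$ and $f$ depends only on the restriction to $A$. In particular, $\pE f\geq0$ for every $\ell$-positive $f$.
\end{lemma}

\begin{proof}
For a partition $\pi$ of $V$ let $\zeta_\pi(\PP)=[\pi\text{ refines }\PP]$. These functions are linearly independent, because their matrix is triangular with unit diagonal. For the same reason, the functions that depend only on the restriction to $A$ are spanned by those $\zeta_\pi$ for which all non-singleton parts of $\pi$ lie in $A$. For such a $\pi$ set $\pE\zeta_\pi=\E_{\mu_A}\zeta_\pi$. By consistency this does not depend on the choice of $A$. Now extend linearly.\qed
\end{proof}

Thus a linear identity between $\ell$-local functions that holds for every true partition remains valid after applying $\pE$. We will also use the following familiar way of turning random sets into partitions.

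\begin{lemma}[\cite{KT02}]\label{cover-lem}
Let $S$ be a random subset of $Q\subseteq V$ and let $\alpha>0$. Suppose that $\Pr(u\in S)\geq\alpha$ and $\Pr(|S\cap\{u,v\}|=1)\leq\alpha x_{uv}$ for all distinct $u,v\in Q$. Then an expected $O(\alpha^{-1}\log n)$ samples of $S$ yield a partition of $Q$ into subsets of these samples, which separates $u$ and $v$ with probability at most $x_{uv}$.
\end{lemma}

\begin{proof}
Draw independent samples until $Q$ is covered, and assign each vertex to the first sample that contains it. Then $u$ and $v$ are separated only if the first sample that meets $\{u,v\}$ contains exactly one of them. This has probability at most $\alpha x_{uv}/\alpha$.\qed
\end{proof}

Finally we state three published results. The first is the hierarchical form of the tree embedding theorem of Fakcharoenphol, Rao, and Talwar. Throughout, $h=\lceil3\log n\rceil+1$.

\begin{proposition}[\cite{FRT04}]\label{frt-prop}
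There is a constant $\gamma$ with the following property. Let $d$ be a metric on $V$ whose non-zero distances lie between $n^{-3}$ and $1$. Then there is a random sequence of partitions $\QQ_0=\{V\},\QQ_1,\ldots,\QQ_h$, each refining the previous one, such that the parts of $\QQ_i$ have diameter at most $2^{-i}$, and for all $u,v$
\[
\E\sum_{i=1}^h2^{-i}\,[\QQ_i\text{ separates }u,v]\;\leq\;\gamma\ln n\cdot d(u,v).
\]
\end{proposition}

The second is the existence of orthogonal separators, stated here for unit vectors as in~\cite[Section~2]{Bansal14}.

\begin{proposition}[\cite{CMM06}]\label{cmm-prop}
Fix $\beta\in(0,1)$ and let $m\geq2$. Let $(\bar u)_{u\in Q}$ be unit vectors with non-negative inner products, whose squared distances satisfy the triangle inequality. Then there are $\alpha\geq1/\mathrm{poly}(|Q|,m)$ and $D=O_\beta(\sqrt{\log(2|Q|)\log m})$, and a random set $S\subseteq Q$ that can be sampled in polynomial time, such that for all distinct $u,v\in Q$:
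\begin{itemize}
\item[(a)] $\Pr(u\in S)=\alpha$;
\item[(b)] $\Pr(u,v\in S)\leq\alpha/m$ whenever $\|\bar u-\bar v\|^2\geq\beta$;
\item[(c)] $\Pr(|S\cap\{u,v\}|=1)\leq\alpha D\|\bar u-\bar v\|^2$.
\end{itemize}
\end{proposition}

\begin{proposition}[\cite{ARV09}]\label{arv-prop}
In a graph with $N\geq2$ vertices, one can find in randomized polynomial time a non-empty set of at most $N/2$ vertices whose expansion is within a factor $O(\sqrt{\log N})$ of the least expansion of such a set.
\end{proposition}

\section{Construction of the center distributions}\label{centers-sec}

From now on let
\[
T=\lceil144\gamma^2\ln^3n\rceil\qquad\text{and}\qquad\ell=(T+2)(h+3)=O(\log^4n).
\]
In this section we fix an arbitrary pseudo-partition $\nu$ of level $\ell$, with kernel $K$ and functional $\pE$. It need not be $s$-bounded, and $K$ need not be positive semidefinite. For every vertex $u$ we construct a probability vector $p_u\in\mathbb{R}^V$ with $p_u(w)\leq K(u,w)$, so that adjacent vertices get similar vectors on average. We first define $p_u$ for a true partition, using only local functions, and then we apply $\pE$. The construction is used only in the analysis.

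\subsection{The tree of clusters}

Apply Proposition~\ref{frt-prop} to the metric $d(u,v)=\max\{1-K(u,v),n^{-3}\}$, where $u\neq v$. The parts of $\QQ_0,\ldots,\QQ_h$ are the \emph{nodes} of a rooted tree of depth $h$. Equal sets on different levels count as different nodes. The root is $V$, and the leaves are the singletons because $2^{-h}<n^{-3}$. Denote the parent of a node $C$ by $C^+$, and choose in every node $C$ an arbitrary \emph{representative} $z_C\in C$.

If $C\in\QQ_i$ with $i\geq1$, then $1-K(z_C,z_{C^+})\leq2^{1-i}$. An edge separated by $\QQ_i$ lies in the boundary of two nodes of $\QQ_i$. Hence we can fix an outcome of Proposition~\ref{frt-prop} for which
\begin{equation}\label{tree-eq}
\sum_{C\text{ not the root}}c(\partial C)\bigl(1-K(z_C,z_{C^+})\bigr)\;\leq\;4\gamma\ln n\cdot\val(\nu).
\end{equation}

\subsection{A random walk inside the parts}

Let now $\PP$ be a true partition of $V$.

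\begin{definition}\label{top-def}
A node $C$ is a \emph{top} if $z_C\not\sim z_{C'}$ for every proper ancestor $C'$ of $C$. For a vertex $u$, let $\tp(u)$ be the highest node $C$ with $u\in C$ and $u\sim z_C$. An edge $uv$ is a \emph{link} if $u\sim v$ and $\tp(u)\neq\tp(v)$.
\end{definition}

The node $\tp(u)$ exists, since the leaf $\{u\}$ is a candidate, and it is a top. The following is immediate from the definition.

\begin{observation}\label{top-obs}
If $C$ is a top, then $\tp(u)=C$ if and only if $u\in C$ and $u\sim z_C$.
\end{observation}

For a node $C$ and an arc $a=(u,v)$ that leaves $C$, let
\[
\nxt(C,a)=\begin{cases}\tp(v)&\text{if }u\sim v\sim z_C,\\ C&\text{otherwise.}\end{cases}
\]
We define a random walk on the nodes. At a node $C$ it draws an arc $a$ leaving $C$ with probability $c_a/c(\partial C)$, and moves to $\nxt(C,a)$. If $\partial C=\emptyset$, it stays at $C$. A walk that starts at a top visits only tops, and their representatives all lie in one part of $\PP$.

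\begin{lemma}\label{walk-lem}
Let $C$ be a top and let $a=(u,v)$ be an arc. Then $a$ leaves $C$ and $\nxt(C,a)\neq C$ if and only if $uv$ is a link and $\tp(u)=C$. In this case $\nxt(C,a)=\tp(v)$. Furthermore, the measure that gives mass $c(\partial C)$ to every top $C$ is stationary for the walk.
\end{lemma}

\begin{proof}
Suppose that $a$ leaves $C$ and $\nxt(C,a)\neq C$. Then $u\sim v\sim z_C$, so $\tp(u)=C$ by Observation~\ref{top-obs}, and $\tp(v)=\nxt(C,a)\neq C$. Conversely, suppose that $uv$ is a link and $\tp(u)=C$. Then $v\sim u\sim z_C$, and $v\notin C$ by Observation~\ref{top-obs}. Thus $a$ leaves $C$ and $\nxt(C,a)=\tp(v)\neq C$.

For distinct tops $C$ and $C'$, the mass $c(\partial C)$ times the probability of moving from $C$ to $C'$ is therefore the weight of the links $uv$ with $\tp(u)=C$ and $\tp(v)=C'$. This is symmetric in $C$ and $C'$, so the measure is stationary.\qed
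\end{proof}

Let $g_j(C)\in\mathbb{R}^V$ be the distribution of the representative of the node reached from $C$ after $j$ steps. Define
\[
\bar g(C)=\frac1T\sum_{j=0}^{T-1}g_j(C)\qquad\text{and}\qquad p_u^{\PP}=\bar g(\tp(u)).
\]
Then $p_u^\PP$ is a probability vector supported on the part of $u$.

We record how these objects depend on $\PP$. The functions $[C\text{ is a top}]$ and $[\tp(u)=C]$ are $(h+1)$-local, and $[\nxt(C,a)=C']$ is $(h+3)$-local. The probabilities $c_a/c(\partial C)$ do not depend on $\PP$. Summing over all trajectories, we see that every coordinate of $g_j(C)$ is $j(h+3)$-positive, and that every coordinate of $p_u^\PP$ is $T(h+3)$-positive. The function $[uv\text{ is a link}]$ is $(2h+2)$-local. Hence all functions to which $\pE$ is applied below lie in the span of the $\ell$-local functions.

\subsection{The distributions $p_u$}

For every vertex $u$ and every arc $a=(u,v)$ define, coordinate by coordinate,
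\[
p_u=\pE\,p_u^\PP\qquad\text{and}\qquad\Delta_a=\pE\bigl([uv\text{ is a link}]\,(p_v^\PP-p_u^\PP)\bigr).
\]
Let also $\Vol=\sum_Cc(\partial C)\,\pE[C\text{ is a top}]$. The root has empty boundary. For every other node, $[z_C\not\sim z_{C^+}]-[C\text{ is a top}]$ is a non-negative local function. Therefore~(\ref{tree-eq}) gives
\begin{equation}\label{vol-eq}
\Vol\leq4\gamma\ln n\cdot\val(\nu).
\end{equation}
The next lemma is the central step. It says that, on average, the walk forgets at which end of a link it started.

\begin{lemma}\label{forget-lem}
$\displaystyle\sum_{a}c_a\|\Delta_a\|_1\leq6\,\Vol\sqrt{\frac{\ln n}{T}}$, where $a$ ranges over all arcs.
\end{lemma}

\begin{proof}
For every arc $a$ choose $\sigma_a\in\{-1,1\}^V$ with $\langle\sigma_a,\Delta_a\rangle=\|\Delta_a\|_1$. These vectors do not depend on $\PP$. A \emph{record} is a sequence
\[
\omega=(X_0,a_0,b_0,X_1,a_1,b_1,\ldots,X_{T-1},a_{T-1},b_{T-1},X_T),
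\]
where each $X_t$ is a node with non-empty boundary, and $a_t,b_t$ are arcs that leave $X_t$. For a true partition $\PP$ let
\[
m_\PP(\omega)=[X_0\text{ is a top}]\,c(\partial X_0)\prod_{t=0}^{T-1}\frac{c_{a_t}c_{b_t}}{c(\partial X_t)^2}\,[X_{t+1}=\nxt(X_t,a_t)].
\]
This measure describes the walk started from the stationary measure of Lemma~\ref{walk-lem}. At time $t$ the walk uses the arc $a_t$, and it draws an independent spare arc $b_t$ which it ignores. Since $m_\PP(\omega)$ is non-negative and $\ell$-local, $m(\omega)=\pE\,m_\PP(\omega)$ is a non-negative measure on the records. Its total mass is $\Vol$. We estimate in two ways the quantity
\[
Z=\sum_\omega m(\omega)\,M_\omega(z_{X_T}),\qquad\text{where}\qquad M_\omega(w)=\sum_{t=0}^{T-1}\bigl(\sigma_{a_t}(w)-\sigma_{b_t}(w)\bigr).
\]

\emph{Lower bound.} Fix $\PP$. In the following sums, $(C,a)$ ranges over the tops $C$ and the arcs $a$ that leave $C$. By stationarity, for every $t$,
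\begin{align*}
\sum_\omega m_\PP(\omega)\,\sigma_{a_t}(z_{X_T})&=\sum_{(C,a)}c_a\bigl\langle\sigma_a,\,g_{T-t-1}(\nxt(C,a))\bigr\rangle,\\
\sum_\omega m_\PP(\omega)\,\sigma_{b_t}(z_{X_T})&=\sum_{(C,a)}c_a\bigl\langle\sigma_a,\,g_{T-t}(C)\bigr\rangle.
\end{align*}
Subtracting and summing over $t$, we obtain
\begin{align*}
\sum_\omega m_\PP(\omega)M_\omega(z_{X_T})={}&T\sum_{(C,a)}c_a\bigl\langle\sigma_a,\,\bar g(\nxt(C,a))-\bar g(C)\bigr\rangle\\
&+\sum_{(C,a)}c_a\bigl\langle\sigma_a,\,g_0(C)-g_T(C)\bigr\rangle.
\end{align*}
By Lemma~\ref{walk-lem}, the first sum on the right equals
\[
\sum_{a=(u,v)}c_a\,[uv\text{ is a link}]\,\langle\sigma_a,\,p_v^\PP-p_u^\PP\rangle.
\]
For the second sum, note that the function
\[
2+\langle\sigma_a,g_0(C)-g_T(C)\rangle=\sum_w(1+\sigma_a(w))\,g_0(C)(w)+\sum_w(1-\sigma_a(w))\,g_T(C)(w)
\]
is $\ell$-positive, even after multiplication by $[C\text{ is a top}]$. Applying $\pE$, we conclude that
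\begin{equation}\label{lower-eq}
Z\geq T\sum_ac_a\|\Delta_a\|_1-2\,\Vol.
\end{equation}

\emph{Upper bound.} If $\Vol=0$ then $Z=0$, and the lemma follows from~(\ref{lower-eq}). Otherwise draw a record from the probability distribution $m/\Vol$. Consider a prefix $(X_0,a_0,b_0,\ldots,X_t)$ and two arcs $a,b$ that leave $X_t$. For every $\PP$, the $m_\PP$-mass of the records that continue this prefix with $a,b$ equals $c_ac_b/c(\partial X_t)^2$ times the $m_\PP$-mass of all records with this prefix. This is a linear identity, so it holds for $m$ as well. Hence, given the prefix, $a_t$ and $b_t$ are independent and identically distributed.

It follows that, for every fixed $w$, the partial sums of $M_\omega(w)$ form a martingale whose increments are at most $2$ in absolute value. By Hoeffding's lemma, $\E\,e^{\lambda M_\omega(w)}\leq e^{2\lambda^2T}$ for all $\lambda>0$. Taking $\lambda=\sqrt{\ln n/(2T)}$, we get
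\[
\frac{Z}{\Vol}\leq\E\max_wM_\omega(w)\leq\frac1\lambda\ln\sum_w\E\,e^{\lambda M_\omega(w)}\leq\frac{\ln n}{\lambda}+2\lambda T=\sqrt{8T\ln n}.
\]
Together with~(\ref{lower-eq}) this proves the lemma, since $2+\sqrt{8T\ln n}\leq6\sqrt{T\ln n}$.\qed
\end{proof}

\begin{theorem}\label{centers-thm}
For every pseudo-partition $\nu$ of level $\ell$ with kernel $K$, there are probability vectors $p_u\in\mathbb{R}^V$, $u\in V$, such that $p_u(w)\leq K(u,w)$ for all $u,w$, and
\[
\sum_{uv\in E}c_{uv}\|p_u-p_v\|_1\leq3\val(\nu).
\]
\end{theorem}

\begin{proof}
The coordinates of $p_u^\PP$ are $\ell$-positive and sum to $1$, so $p_u$ is a probability vector. As $p_u^\PP$ is supported on the part of $u$, the function
\[
[u\sim w]-p_u^\PP(w)=[u\sim w]\sum_{w'\neq w}p_u^\PP(w')
\]
is $\ell$-positive. Hence $p_u(w)\leq K(u,w)$.

Let $uv$ be an edge. If $u\sim v$ and $uv$ is not a link, then $p_u^\PP=p_v^\PP$. Therefore
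\[
p_v-p_u=\pE\bigl([u\not\sim v]\,p_v^\PP\bigr)-\pE\bigl([u\not\sim v]\,p_u^\PP\bigr)+\Delta_{(u,v)}.
\]
Each of the first two vectors is non-negative, and its coordinates sum to $1-K(u,v)$. So these two terms contribute at most $2\val(\nu)$ in total. Every edge has two arcs, and their vectors $\Delta_a$ are opposite. By Lemma~\ref{forget-lem} and~(\ref{vol-eq}), the third term thus contributes at most
\[
3\,\Vol\sqrt{\ln n/T}\leq12\gamma\sqrt{\ln^3n/T}\cdot\val(\nu)\leq\val(\nu).
\]
This proves the theorem.\qed
\end{proof}

\section{Balanced partitions of general graphs}\label{partition-sec}

We now round an $s$-bounded pseudo-partition in two stages. The first stage costs a factor $O(r)$ and leaves parts that are too large by a factor $M=(2s)^{1/(r-1)}$. The second stage removes this excess and costs a factor $O(\sqrt{\log s\log M})$. The two costs are added, not multiplied, and balancing them gives the exponent $2/3$.

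\subsection{Two rounding stages}

\begin{lemma}\label{coarse-lem}
Let $\mu$ be an $s$-bounded pseudo-partition of level $\ell$, and let $r\geq2$ be an integer. Given the kernel of $\mu$, one can sample in expected time $\mathrm{poly}(n,r)$ a partition of $V$ into parts of size at most $s(2s)^{1/(r-1)}$, whose expected cost is at most $6r\val(\mu)$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of $\mu$. For $|A|\leq\ell$, let $\nu_A$ be the distribution of the common refinement of $r$ independent samples from $\mu_A$. Refinement commutes with restriction, so $\nu$ is a pseudo-partition of level $\ell$. Its kernel has the entries $K(u,w)^r$. Since $1-x^r\leq r(1-x)$ for $0\leq x\leq1$, we have $\val(\nu)\leq r\val(\mu)$. By Theorem~\ref{centers-thm}, there are probability vectors $p_u$ with
\[
p_u(w)\leq K(u,w)^r\qquad\text{and}\qquad\sum_{uv\in E}c_{uv}\|p_u-p_v\|_1\leq3r\val(\mu).
\]
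Such vectors can be found by a linear program of polynomial size.

Let $\theta=(2s)^{-r/(r-1)}$ and $q_u(w)=\max\{p_u(w)-\theta,0\}$. Then
\[
p_u(w)-q_u(w)=\min\{p_u(w),\theta\}\leq p_u(w)^{1/r}\theta^{(r-1)/r}\leq\frac{K(u,w)}{2s}.
\]
As $\mu$ is $s$-bounded, $\sum_wq_u(w)\geq1/2$. Moreover $\|q_u-q_v\|_1\leq\|p_u-p_v\|_1$.

Choose a vertex $w$ and a number $\xi$ between $0$ and $1$, uniformly and independently, and let $S=\{u:q_u(w)>\xi\}$. Every $u\in S$ has $K(u,w)>\theta^{1/r}=(2s)^{-1/(r-1)}$. Since $K$ is symmetric and $\mu$ is $s$-bounded, $|S|\leq s(2s)^{1/(r-1)}$. Furthermore,
\[
\Pr(u\in S)\geq\frac1{2n}\qquad\text{and}\qquad\Pr(|S\cap\{u,v\}|=1)=\frac{\|q_u-q_v\|_1}{n}.
\]
Lemma~\ref{cover-lem} now gives a partition that separates $u$ and $v$ with probability at most $2\|p_u-p_v\|_1$.\qed
\end{proof}

\begin{lemma}\label{fine-lem}
Fix $\eps\in(0,1]$. Let $\mu$ be an $s$-bounded pseudo-partition of level $\ell$ whose kernel $K$ is positive semidefinite. Given $K$, one can sample in expected polynomial time a partition of $V$ into parts of size at most $(1+\eps)s$, whose expected cost is $O_\eps(\log^{2/3}(2s))\cdot\val(\mu)$.
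\end{lemma}

\begin{proof}
Let $L=\log(2s)$ and $r=1+\lceil L^{2/3}\rceil$. Lemma~\ref{coarse-lem} gives a partition of expected cost $O(L^{2/3})\val(\mu)$ into parts of size at most $Ms$, where $M=2^{L^{1/3}}$. We subdivide each of its parts $Q$.

Let $\bar u$, $u\in Q$, be unit vectors with $\langle\bar u,\bar v\rangle=K(u,v)$. Then $\|\bar u-\bar v\|^2=2(1-K(u,v))$, so Proposition~\ref{cmm-prop} applies. We use it with $\beta=\eps/2$ and $m=\lceil4M/\eps\rceil$, and obtain a random set $S$ with
\[
D=O_\eps\bigl(\sqrt{L\cdot L^{1/3}}\bigr)=O_\eps(L^{2/3}).
\]
Call $w$ \emph{near} $u$ if $\|\bar u-\bar w\|^2<\beta$, that is, if $K(u,w)>1-\eps/4$. At most $s/(1-\eps/4)\leq(1+\eps/2)s$ vertices are near $u$. Given that $u\in S$, the expected number of vertices of $S$ that are not near $u$ is at most $Ms/m\leq\eps s/4$. By Markov's inequality, given that $u\in S$, we have $|S|\leq(1+\eps)s$ with probability at least $1/2$.

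Replace $S$ by the empty set whenever $|S|>(1+\eps)s$. The new set contains each vertex of $Q$ with probability at least $\alpha/2$, and it still satisfies~(c). Lemma~\ref{cover-lem} gives a partition of $Q$ that separates $u$ and $v$ with probability at most $4D(1-K(u,v))$. Summed over all parts $Q$, the additional expected cost is $O_\eps(L^{2/3})\val(\mu)$.\qed
\end{proof}

\subsection{The approximation algorithms}

In this subsection the input graph is unweighted. By Markov's inequality and independent repetition, the above bounds on the expected cost hold with high probability, up to a factor $2$. All algorithms below are randomized, and their guarantees hold with high probability.

\begin{theorem}\label{constant-thm}
Let $\OPT_s$ be the least cost of a partition of $G$ into parts of size at most $s$. For every fixed $\eps\in(0,1]$, each of the following can be computed in time $n^{O(\log^4n)}$:
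\begin{itemize}
\item[(a)] a partition into parts of size at most $2s^{1+\eps}$, of cost $O(1/\eps)\cdot\OPT_s$;
\item[(b)] a partition into parts of size at most $(1+\eps)s$, of cost $O_\eps(\log^{2/3}(2s))\cdot\OPT_s$.
\end{itemize}
\end{theorem}

\begin{proof}
If all connected components have size at most $s$, output them. Otherwise $\OPT_s\geq1$. Compute an $s$-bounded pseudo-partition of level $\ell$ with positive semidefinite kernel and least value. This value is at most $\OPT_s+|E|/n^3\leq2\,\OPT_s$. For~(a) apply Lemma~\ref{coarse-lem} with $r=1+\lceil1/\eps\rceil$, and for~(b) apply Lemma~\ref{fine-lem}.\qed
\end{proof}

Part~(a) also covers \textsc{Balanced $k$-Partition} with $s=\lceil n/k\rceil$. Indeed, if we put the computed parts one by one into the currently lightest of $k$ bins, then no bin receives more than $s+2s^{1+\eps}$ vertices. Running~(a) with a smaller constant in place of $\eps$ is not needed to absorb the extra $s$: we may instead give a bin of its own to each part with more than $s$ vertices, of which there are fewer than $k$, and then distribute the remaining parts in the above way. All bins then have size at most $2s^{1+\eps}$.

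Next we treat a single small set. Here the graph need not have any cheap partition, so we first reweight its edges.

\begin{theorem}\label{sse-thm}
Let $\Phi_s$ be the least expansion of a non-empty set of at most $s$ vertices. For every fixed $\eps\in(0,1]$, each of the following can be computed in time $n^{O(\log^4n)}$:
\begin{itemize}
\item[(a)] a non-empty set of size at most $2s^{1+\eps}$ and expansion $O(1/\eps)\cdot\Phi_s$;
\item[(b)] a non-empty set of size at most $(1+\eps)s$ and expansion $O_\eps(\log^{2/3}(2s))\cdot\Phi_s$.
\end{itemize}
\end{theorem}

\begin{proof}
If some connected component has size at most $s$, output it. Otherwise $\Phi_s\geq1/n$. Consider families of distributions $\eta_A$ on the subsets $S$ of $A$, for $|A|\leq\ell$, that are consistent under restriction. Write
\[
X(u,w)=\Pr(u,w\in S),\qquad x_u=X(u,u),\qquad y_{uv}=x_u+x_v-2X(u,v).
\]
We minimize $\sum_{uv\in E}y_{uv}$ subject to the following constraints: $X$ is positive semidefinite, $\sum_ux_u=1$, and $\sum_wX(u,w)\leq sx_u$ for all $u$. If $S^*$ attains $\Phi_s$, then the random set that equals $S^*$ with probability $1/|S^*|$, and is empty otherwise, is feasible. Hence the optimum is at most $\Phi_s$.

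From an optimal solution we define a pseudo-partition $\mu$. To sample from $\mu_A$, draw independent sets $S_1,S_2,\ldots$ from $\eta_A$, and group the vertices by the first set that contains them. Vertices with $x_u=0$ become singletons. These distributions are consistent. For $x_u,x_w>0$ the kernel is the Jaccard similarity
\[
K(u,w)=\frac{X(u,w)}{x_u+x_w-X(u,w)}=\sum_{j\geq1}\left(\frac{X(u,w)}{x_u+x_w}\right)^j.
\]
The matrix with entries $1/(x_u+x_w)=\int_0^\infty e^{-tx_u}e^{-tx_w}\,dt$ is positive semidefinite. By the Schur product theorem, so is $K$. The denominator $x_u+x_w-X(u,w)$ is at least $\max\{x_u,x_w\}$. Therefore $\mu$ is $s$-bounded, and $\max\{x_u,x_v\}(1-K(u,v))\leq y_{uv}$ for every edge $uv$. Both facts also hold for vertices with $x_u=0$.

Give the edges the weights $c_{uv}=\max\{x_u,x_v\}$, and discard those of weight $0$. Then $c(E)\leq n$, and so $\val(\mu)\leq\Phi_s+n^{-2}\leq2\Phi_s$. By Lemma~\ref{coarse-lem} or Lemma~\ref{fine-lem}, we obtain a partition $\QQ$ with parts of the required size. Its weighted cost is at most $\rho\Phi_s$, where $\rho=O(1/\eps)$ in case~(a) and $\rho=O_\eps(\log^{2/3}(2s))$ in case~(b).

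For $Q\in\QQ$ and $0<\xi\leq1$ let $Q_\xi=\{u\in Q:x_u\geq\xi\}$. Then $\int_0^1\sum_Q|Q_\xi|\,d\xi=1$. Now consider $\int_0^1\sum_Q|\partial Q_\xi|\,d\xi$, with boundaries taken in the original graph. An edge inside a part contributes $|x_u-x_v|\leq y_{uv}$, and an edge between two parts contributes $x_u+x_v\leq2c_{uv}$. So this integral is at most $(1+2\rho)\Phi_s$. Hence some non-empty $Q_\xi$ has expansion at most $(1+2\rho)\Phi_s$, and we find it by trying all of them.\qed
\end{proof}

It remains to pack small parts into exactly $k$ almost equal bins. We adapt the method of Andreev and R\"acke~\cite{AR06}. Because we start from parts of size at most $2s$, its recursion has only constant depth.

\begin{lemma}\label{pack-lem}
Fix $\eps\in(0,1]$. Let $s=\lceil n/k\rceil$, and let $\OPT$ be the least cost of a balanced $k$-partition. Given a partition $\QQ$ into parts of size at most $2s$, one can compute in polynomial time a partition into at most $k$ parts of size at most $(1+\eps)s$, whose cost exceeds that of $\QQ$ by at most $O_\eps(\sqrt{\log(2s)})\cdot\OPT$.
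\end{lemma}

\begin{proof}
Let $\delta=\eps/10$, and let $\rho=O(\sqrt{\log(2s)})$ be the ratio of Proposition~\ref{arv-prop} for graphs with at most $2s$ vertices. Call a set \emph{small} if it has at most $\delta s$ vertices, and \emph{large} otherwise.

We \emph{split} a set $Q$ with $|Q|\geq2$ by the procedure of Leighton and Rao~\cite{LR99}. Start with $R=Q$. While $|R|>(1-\delta)|Q|$, apply Proposition~\ref{arv-prop} to $G[R]$ and remove the returned set from $R$. The final sets $R$ and $Q\setminus R$ are the children of $Q$. Each removal keeps at least half of $R$, so $|Q\setminus R|\leq(1+\delta)|Q|/2$. Thus both children have size at most $(1-\delta)|Q|$. Starting from the parts of $\QQ$, split every large set that is not a singleton. This gives a forest of depth $O(\delta^{-1}\log(2/\delta))$.

Fix an optimal balanced $k$-partition $\PP^*$, and let $\OPT(Q)$ be the number of edges inside $Q$ that it cuts. Call $Q$ \emph{pure} if some part of $\PP^*$ contains more than $(1-4\delta)|Q|$ of its vertices. We claim that splitting a set $Q$ that is not pure cuts at most $\rho\,\OPT(Q)/\delta$ edges.

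Indeed, some union $W$ of parts of $\PP^*$ satisfies $2\delta|Q|\leq|W\cap Q|\leq(1-2\delta)|Q|$. If one part contains at least $2\delta|Q|$ vertices of $Q$, take that part. Otherwise add parts until this bound is first reached. Whenever Proposition~\ref{arv-prop} is applied, both $R\cap W$ and $R\setminus W$ have at least $\delta|Q|$ vertices. So the returned set has expansion at most $\rho\,\OPT(Q)/(\delta|Q|)$ in $G[R]$. The removed sets have fewer than $|Q|$ vertices in total, and the claim follows.

A \emph{pruning} is a family of sets of the forest that partitions $V$. Round the size of every large set up to a multiple of $\delta^2s$. A pruning is \emph{packable} if its large sets, with these rounded sizes, fit into $k$ bins of capacity $(1+\eps)s$.

Consider the pruning that consists of the highest sets that are small or pure. It exists, because singletons are pure. The sets at any one depth of the forest are disjoint. By the claim, the cost of this pruning therefore exceeds that of $\QQ$ by $O(\rho\,\delta^{-2}\log(2/\delta))\cdot\OPT$. To see that it is packable, put each of its large sets into the bin of the part of $\PP^*$ that makes it pure. Rounding enlarges a large set by a factor of at most $1+\delta$. Hence every bin has load at most $(1+\delta)s/(1-4\delta)\leq(1+\eps)s$.

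There are only $O(\delta^{-2})$ rounded sizes. The \emph{signature} of a pruning lists how many of its large sets have each of these sizes, so there are $n^{O(\delta^{-2})}$ signatures. The cost of a pruning, beyond that of $\QQ$, is the sum of the costs of the splits above its sets. Dynamic programming over the forest thus finds a cheapest pruning for every signature. A second dynamic program, over the bins, determines which signatures are packable and finds the packings.

Take a cheapest packable pruning and pack its large sets. Then add its small sets one by one to a bin that currently has the fewest vertices. Such a bin has at most $n/k\leq s$ vertices before the addition, so no bin ever exceeds $(1+\eps)s$.\qed
\end{proof}

Every balanced $k$-partition has parts of size at most $s=\lceil n/k\rceil$, so $\OPT_s\leq\OPT$. Applying Theorem~\ref{constant-thm}(b) and then Lemma~\ref{pack-lem}, we obtain our main result.

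\begin{theorem}\label{main-thm}
For every fixed $\eps>0$ there is a randomized algorithm with running time $n^{O(\log^4n)}$ that, given a graph $G$ and an integer $k\leq n$, partitions $G$ into at most $k$ parts of size at most $(1+\eps)\lceil n/k\rceil$. With high probability, the number of cut edges is within a factor $O_\eps(\log^{2/3}(2n/k))$ of the least cost of a balanced $k$-partition of $G$.
\end{theorem}

\section{Concluding Remarks}\label{conclusions}

We have shown that \textsc{Balanced $k$-Partition} and \textsc{Small Set Expansion} can be approximated within $O(\log^{2/3}n)$ in quasi-polynomial time, with an arbitrarily small constant violation of the size bound. Three questions remain.

The first is whether this ratio can be reached in polynomial time. Our rounding reads only the kernel $K$ and takes polynomial time. The higher levels of the relaxation serve only to guarantee that the linear program in Lemma~\ref{coarse-lem} has a cheap solution.

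The second is whether the ratio $O(\sqrt{\log n})$, which is known for constant $k$, holds for every $k$. Our two rounding stages cost the same when the first one leaves parts that are too large by a factor of about $2^{(\log n)^{1/3}}$, so this is the case that a better algorithm has to handle.

The third is whether the ratio $O(\log^{2/3}n)$ extends to \textsc{Min-Bisection} with exactly equal sides. Theorem~\ref{sse-thm} deals with the obstacle posed by small sets, but it gives no control over their exact size.

\end{document}
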